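\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{microtype}

\hypersetup{hidelinks}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\Res}{Res}

\title{The Entropy Problem for Algebraic Actions of Amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(\Gamma\) be a countable amenable group and let \(M\) be a finitely generated \(\Z\Gamma\)-module. The entropy of the dual action was expressed through determinants by Yuzvinskii for \(\Gamma=\Z\), by Lind, Schmidt and Ward for \(\Gamma=\Z^d\), and by Li and Thom for modules with a finite free resolution. We prove a determinant formula valid for every \(\Gamma\) and every \(M\): the entropy is the least exponential growth rate of the covolumes of lattices of relations of almost full rank. We use it to compute the entropy whenever \(\Gamma\) is a multiplicative subgroup of a field and \(M\) is the ring it generates. For the group of all roots of unity the answer is \(e^{-\gamma}/2\), where \(\gamma\) is Euler's constant.
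\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let \(\Gamma\) be a countable amenable group and let \(M\) be a countable left module over the integral group ring \(\Z\Gamma\). Then \(\Gamma\) acts by automorphisms on the compact dual group \(\widehat M\). Such an action is called \emph{algebraic}. Its topological entropy equals its entropy with respect to Haar measure \cite{Den}, and we write \(h(M)\) for the common value. Since \(h(M)\) is the supremum of the entropies of the finitely generated submodules of \(M\), we may assume that
\[
        M=(\Z\Gamma)^d/J .
\]
We call the elements of the submodule \(J\) \emph{relations}. The basic problem is to compute \(h(M)\) from \(J\) in terms of determinants.

Yuzvinskii \cite{Y} solved this problem for \(\Gamma=\Z\) in 1967. Lind, Schmidt and Ward \cite{LSW} solved it for free abelian groups of finite rank, where the answer is a sum of logarithmic Mahler measures. For general \(\Gamma\), Deninger \cite{Den} proposed replacing the Mahler measure by the Fuglede--Kadison determinant \(\det_{\mathcal N\Gamma}\). After work of Deninger and Schmidt \cite{DS} and of Li \cite{Li}, the following theorem was proved in \cite{LT}.

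\begin{theorem}[Li--Thom]\label{thm:LT}
Suppose that \(J\) is generated by the rows of a \(t\times d\) matrix \(f\) over \(\Z\Gamma\) which is injective on \(\ell^2(\Gamma)^d\). Then \(h(M)\leq\log\det_{\mathcal N\Gamma}f\), with equality if \(t=d\).
\end{theorem}

Li and Thom also identify \(h(M)\) with \(L^2\)-torsion when \(M\) has a finite free resolution of Euler characteristic zero. As they point out, the structure theory that allows \cite{LSW} to treat all modules is not available for general amenable groups. Their methods give an inequality for a finitely presented module, and do not apply to a module that needs infinitely many relations. Such modules already occur for abelian groups that are not finitely generated. Miles \cite{Mi} studied this case when \(\Gamma\) is torsion-free; see also Bj\"orklund and Miles \cite{BM} for locally normal groups.

Our main result requires no hypothesis on \(J\). For a finite set \(F\subseteq\Gamma\), let \(J_F\) be the group of relations supported on \(F\). It is a lattice in \(\Z^{F\times[d]}\). The determinant \(\det L\) of a lattice \(L\) is its covolume in its own span, that is, the square root of the Gram determinant of a basis.

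\begin{theorem}\label{thm:main}
Let \(\Gamma\) be a countable amenable group and let \(M=(\Z\Gamma)^d/J\). Then
\[
        h(M)=\lim_{\varepsilon\downarrow0}\ \inf
        \left\{\frac{\log\det L}{|F|}\ :\ L\leq J_F,\ \ \rank L\geq(d-\varepsilon)|F|\right\},
\]
where \(F\) ranges over the nonempty finite subsets of \(\Gamma\) and \(\inf\emptyset=\infty\).
\end{theorem}

For a finitely presented module the optimization can be carried out once and for all, whatever the shape of the presentation matrix.

\begin{theorem}\label{thm:fp}
Suppose that \(J\) is generated by \(f_1,\ldots,f_t\). Let \(R_F\leq J_F\) be the lattice generated by those translates \(sf_j\), \(s\in\Gamma\), which are supported on \(F\). Along any F\o lner sequence the limits
\[
        \delta=\lim_{k\to\infty}\frac{d|F_k|-\rank R_{F_k}}{|F_k|},
        \qquad
        \tau=\lim_{k\to\infty}\frac{\log\det R_{F_k}}{|F_k|}
\]
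exist. If \(\delta=0\) then \(h(M)=\tau\), and if \(\delta>0\) then \(h(M)=\infty\).
\end{theorem}

These formulas are limits of finite determinants rather than closed forms, but they can be evaluated in cases that finite presentations do not reach. Let \(G\) be a countable subgroup of the multiplicative group of a field, and let \(h(G)\) be the entropy of the subring generated by \(G\), regarded as a \(\Z G\)-module. These modules are the quotients of \(\Z G\) by prime ideals on which \(G\) acts faithfully. If \(G\) is finitely generated, then \(h(G)\) is given by \cite{LSW} after passing to a free subgroup of finite index. The general case is as follows.

\begin{theorem}\label{thm:abelian}
Let \(G\) be a countable subgroup of the multiplicative group of a field.
\begin{enumerate}
\item[(i)] If the elements of some torsion-free subgroup of \(G\) satisfy a nontrivial linear relation over \(\Z\), then \(h(G)=\inf_H h(H)<\infty\), where \(H\) ranges over the finitely generated subgroups of \(G\).
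\item[(ii)] Otherwise, let \(P\) be the set of primes which are orders of elements of \(G\). Then
\[
        h(G)=\frac{e^{-\gamma}}{2}\prod_{p\notin P}\left(1-\frac1p\right)^{-1},
\]
where \(\gamma\) is Euler's constant and a divergent product is read as \(\infty\).
\end{enumerate}
\end{theorem}

In particular, the action of the group of all roots of unity on the dual of the ring of all cyclotomic integers has entropy \(e^{-\gamma}/2=0.2807\ldots\). Any finite set of the relations of this ring defines a module of infinite entropy, so this value is not a limit of entropies of finitely presented approximations. As \(P\) varies, case (ii) produces every value in \([e^{-\gamma}/2,\infty]\).

The computation has a finite form. Additive relations among the group \(\mu_n\) of \(n\)-th roots of unity were studied by Ramsey and Graham \cite{RG}, in connection with quasi-independent sets. Linear independence produces exponentially many distinct sums only on the scale \(\varphi(n)\), which can be as small as a constant times \(n/\log\log n\). We find the exact rate on the scale \(n\).

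\begin{theorem}\label{thm:count}
Let \(S_R(n)\) be the number of distinct complex numbers \(\sum_{\zeta\in\mu_n}a_\zeta\zeta\) with \(a_\zeta\in\Z\) and \(\sum a_\zeta^2\leq R^2n\). There is an absolute constant \(R_0\) such that, for each fixed \(R\geq R_0\),
\[
        S_R(n)\geq\exp\bigl(\tfrac12e^{-\gamma}n\bigr)\qquad\text{for all }n\geq1,
\]
while \(\log S_R(n)=(\tfrac12e^{-\gamma}+o(1))n\) as \(n\) tends to infinity through the primorials \(\prod_{p\leq y}p\).
\end{theorem}

We do not determine the corresponding constant for sums with coefficients \(0\) and \(1\).

\subsection{Overview of proof}
By a formula of Peters, \(h(M)\) is the growth rate of the number of classes of \(\Z^{F\times[d]}/J_F\) that contain a vector with bounded entries. We therefore ask how many classes of \(\Z^n/\Lambda\) have a short representative, for an arbitrary lattice \(\Lambda\leq\Z^n\). Every sublattice \(L\leq\Lambda\) gives an upper bound by volume. We show that the best of these bounds,
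\[
        \Delta_\lambda(\Lambda)=\min_{L\leq\Lambda}\bigl(\log\det L+\lambda\,(n-\rank L)\bigr),
\]
is attained by representatives whose entries have mean square \(O(e^{2\lambda})\). The input is that a stable lattice of rank \(r\) has covering radius \(O(\sqrt r)\). This follows from work of Regev and Stephens-Davidowitz \cite{RSD} and the solution of the slicing problem by Klartag and Lehec \cite{KL}. It is essential that no logarithm is lost here. The function \(F\mapsto\Delta_\lambda(J_F)\) is submodular, so its growth rate is an infimum, and Theorems~\ref{thm:main} and~\ref{thm:fp} follow.

For roots of unity, submodularity also shows that the extremal sublattice can be taken to be an ideal. Its determinant is then the square root of a resultant, and \(\Delta_\lambda\) becomes a minimum cut in a weighted graph on the divisors of \(n\). We bound the cut from below by a flow which inserts prime factors in decreasing order. Euler's constant enters through Mertens' theorem.

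\section{Notation}
We write \([d]=\{1,\ldots,d\}\). The letters \(p\) and \(q\) denote primes, \(\varphi\) is Euler's function, and \(\Phi_k\) is the \(k\)-th cyclotomic polynomial. A \emph{F\o lner sequence} is a sequence of nonempty finite sets \(F_k\subseteq\Gamma\) with \(|F_ks\setminus F_k|=o(|F_k|)\) for every \(s\in\Gamma\).

The Euclidean norm is denoted by \(|\cdot|\). For a subgroup \(L\leq\Z^n\) and \(\lambda\geq0\), put
\[
        \corank L=n-\rank L,\qquad v_\lambda(L)=\log\det L+\lambda\corank L,
\]
with \(\det\{0\}=1\). Thus \(\Delta_\lambda(\Lambda)=\min_{L\leq\Lambda}v_\lambda(L)\). Since \((\det L)^2\) is a positive integer, the minimum is attained and is nonnegative. A sublattice is \emph{primitive} if the quotient by it is torsion-free. We use the standard facts \cite{Gr,St} that
\begin{equation}\label{eq:submod}
\begin{gathered}
        \det(L+L')\det(L\cap L')\leq\det L\,\det L',\\
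        \rank(L+L')+\rank(L\cap L')=\rank L+\rank L'.
\end{gathered}
\end{equation}

Let \(B_R(\Lambda)\) be the number of classes of \(\Z^n/\Lambda\) containing a vector \(a\) with \(|a|\leq R\sqrt n\). Let \(N_K(\Lambda)\) be the number of classes containing a vector with all entries in \([-K,K]\).

\section{Lattices of relations and growth}
We start with the volume bound.

\begin{lemma}\label{lem:upper}
For every \(\Lambda\leq\Z^n\), \(\lambda\geq0\) and \(R>0\),
\[
        \log B_R(\Lambda)\leq\Delta_\lambda(\Lambda)+\pi\bigl(R+\tfrac12\bigr)^2e^{-2\lambda}n .
\]
\end{lemma}

\begin{proof}
Let \(L\leq\Lambda\) have corank \(m\), and put \(\rho=(R+\frac12)\sqrt n\). The cubes \(a+[-\frac12,\frac12)^n\), for \(a\) in distinct classes of \(\Z^n/L\), have disjoint images of volume one in \(\R^n/L\). If \(|a|\leq R\sqrt n\), the cube lies within distance \(\rho\) of the span of \(L\). The set of all points within this distance has volume \(\det L\cdot\vol\{x\in\R^m:|x|\leq\rho\}\) modulo \(L\). Moreover,
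\[
        \vol\{x\in\R^m:|x|\leq\rho\}
        \leq\int_{\R^m}\exp\bigl(\pi e^{-2\lambda}(\rho^2-|x|^2)\bigr)\,dx
        =\exp\bigl(\pi e^{-2\lambda}\rho^2+\lambda m\bigr).
\]
Since \(B_R(\Lambda)\leq B_R(L)\), minimizing over \(L\) gives the result.
\end{proof}

The next lemma collects what we need to know about the minimum.

\begin{lemma}\label{lem:min}
Let \(\Lambda\leq\Z^n\) and \(\lambda\geq0\).
\begin{enumerate}
\item[(a)] Let \(L\leq\Lambda\), and let \(\Sigma\subseteq\Lambda\) consist of vectors of norm at most \(e^\lambda\). Then there is \(L'\leq\Lambda\) whose real span contains \(\Sigma\) and which satisfies \(v_\lambda(L')\leq v_\lambda(L)\).
\item[(b)] If \(\Lambda=\Lambda_1\oplus\Lambda_2\) with \(\Lambda_i\leq\Z^{n_i}\) and \(n=n_1+n_2\), then \(\Delta_\lambda(\Lambda)=\Delta_\lambda(\Lambda_1)+\Delta_\lambda(\Lambda_2)\).
\item[(c)] There is a minimizer of \(v_\lambda\) in \(\Lambda\) that contains all others. It is primitive in \(\Lambda\), and it is invariant under every coordinate permutation preserving \(\Lambda\).
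\end{enumerate}
\end{lemma}

\begin{proof}
(a) Adjoining a vector of \(\Sigma\) outside the span of \(L\) lowers the corank by one. It multiplies the determinant by the distance from that vector to the span, which is at most \(e^\lambda\). Repeat this step for as long as possible.

(b) Taking direct sums of sublattices gives the inequality \(\leq\). Conversely, given \(L\leq\Lambda\), let \(L_1=L\cap\Z^{n_1}\) and let \(L_2\) be the projection of \(L\) to \(\Z^{n_2}\). Then \(L_i\leq\Lambda_i\) and \(\rank L=\rank L_1+\rank L_2\). The number \(\det L/\det L_1\) is the determinant of the projection of \(L\) orthogonal to \(L_1\). A further orthogonal projection maps this lattice isomorphically onto \(L_2\), so \(\det L\geq\det L_1\det L_2\).

(c) By \eqref{eq:submod}, the sum of two minimizers is a minimizer. Ascending chains of subgroups of \(\Z^n\) terminate, so there is a largest minimizer, and its uniqueness gives the invariance. It is primitive, because a larger lattice of the same rank has smaller determinant.
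\end{proof}

\section{Covering radii of stable lattices and a counting consequence}
A lattice is \emph{stable} if it has determinant \(1\) and each of its sublattices has determinant at least \(1\). Regev and Stephens-Davidowitz \cite[Section~6]{RSD} bound the covering radius of a stable lattice of rank \(r\) by a constant times \(\sqrt r\) times the supremum of the isotropic constants of convex bodies of dimension at most \(r\). Klartag and Lehec \cite{KL} proved that isotropic constants are bounded. Together these results give the following statement. For another recent approach to covering radius bounds, see Letwin, Reis and Rothvoss \cite{LRR}.

\begin{theorem}[Regev--Stephens-Davidowitz, Klartag--Lehec]\label{thm:cover}
There is an absolute constant \(C_0\geq1\) such that, for every stable lattice \(Q\) of rank \(r\), each point of the span of \(Q\) is within distance \(C_0\sqrt r\) of \(Q\).
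\end{theorem}

We also need the canonical filtration of Stuhler and Grayson \cite{Gr,St}; see also \cite[Section~2]{RSD}. Every lattice \(\Lambda\) has a chain of primitive sublattices
\[
        0=\Lambda_0\subset\Lambda_1\subset\cdots\subset\Lambda_k=\Lambda
\]
such that the projection \(Q_j\) of \(\Lambda_j\) orthogonal to \(\Lambda_{j-1}\) is \(D_j\) times a stable lattice, with \(D_1<\cdots<D_k\). Working one layer at a time, as is done for covering radii in \cite{RSD}, we obtain a converse to Lemma~\ref{lem:upper}.

\begin{lemma}\label{lem:lower}
For every \(\Lambda\leq\Z^n\) and \(\lambda\geq0\), we have \(\log B_R(\Lambda)\geq\Delta_\lambda(\Lambda)\) whenever \(R\geq2C_0e^\lambda\).
\end{lemma}

\begin{proof}
Let \(W_j\) be the span of \(Q_j\), let \(W_0=\Lambda^\perp\), and put \(r_j=\dim W_j\). Then \(\R^n\) is the orthogonal sum of \(W_0,\ldots,W_k\). Let \(V_j\subset W_j\) be the open Voronoi cell of \(Q_j\). It is convex and symmetric, it has volume \(D_j^{r_j}\), and no two of its points differ by a nonzero element of \(Q_j\). By Theorem~\ref{thm:cover} it lies in the ball of radius \(C_0D_j\sqrt{r_j}\). Put
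\[
        U_j=\min\{1,e^\lambda/D_j\}\,V_j\subseteq V_j\qquad(1\leq j\leq k).
\]
Let \(U_0\) be a cube of side \(e^\lambda\) in \(W_0\) centered at the origin, and let \(U=U_0+\cdots+U_k\).

Every \(x\in U\) satisfies \(|x|^2\leq\sum_jC_0^2e^{2\lambda}r_j=C_0^2e^{2\lambda}n\). If \(i\) is the number of indices \(j\) with \(D_j\leq e^\lambda\), then
\[
        \vol U=e^{\lambda r_0}\prod_{j=1}^k\min\{D_j,e^\lambda\}^{r_j}
        =e^{v_\lambda(\Lambda_i)}\geq e^{\Delta_\lambda(\Lambda)}.
\]
Furthermore, \(U\) maps injectively into \(\R^n/\Lambda\). To see this, suppose that two points of \(U\) differ by a nonzero \(w\in\Lambda\), and let \(j\) be minimal with \(w\in\Lambda_j\). Since \(\Lambda_{j-1}\) is primitive, the \(W_j\)-component of \(w\) is a nonzero element of \(Q_j\). It is also a difference of two points of \(V_j\), which is impossible.

Now consider those \(a\in\Z^n\) for which the cube \(a+[-\frac12,\frac12)^n\) meets \(U\). They satisfy \(|a|\leq(C_0e^\lambda+\frac12)\sqrt n\leq R\sqrt n\). The images of their cubes cover the image of \(U\) in \(\R^n/\Lambda\). Each image has volume one and depends only on the class of \(a\). So at least \(\vol U\) classes occur.
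\end{proof}

\begin{corollary}\label{cor:box}
For every \(\Lambda\leq\Z^n\), every \(\lambda\geq0\) and every integer \(K\geq1\),
\[
        -\left(\frac{4C_0^2e^{2\lambda}}{K}+2e^{-K}\right)n
        \ \leq\ \log N_K(\Lambda)-\Delta_\lambda(\Lambda)\ \leq\
        \pi\bigl(K+\tfrac12\bigr)^2e^{-2\lambda}n .
\]
\end{corollary}

\begin{proof}
The upper bound follows from \(N_K\leq B_K\) and Lemma~\ref{lem:upper}. For the lower bound, put \(R=2C_0e^\lambda\). Write a vector \(a\) with \(|a|\leq R\sqrt n\) as \(a'+a''\), where \(a''\) consists of the entries of absolute value greater than \(K\). The number of possibilities for \(a''\) is at most
\[
        e^{R^2n/K}\Bigl(1+2\sum_{j>K}e^{-j^2/K}\Bigr)^n
        \leq\exp\bigl(R^2n/K+2e^{-K}n\bigr),
\]
and \(a'\) lies in one of \(N_K(\Lambda)\) classes. Now apply Lemma~\ref{lem:lower}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:fp}}
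We use the following description of entropy. It is due to Peters \cite{Pe} for \(\Gamma=\Z\), and is proved for amenable groups in \cite[Section~4]{LT}.

\begin{theorem}[Peters' formula]\label{thm:peters}
For every countable \(\Z\Gamma\)-module \(M\) and every F\o lner sequence,
\[
        h(M)=\sup_E\lim_{k\to\infty}\frac1{|F_k|}\log\Bigl|\sum_{s\in F_k}sE\Bigr|,
\]
where \(E\) ranges over the nonempty finite subsets of \(M\).
\end{theorem}

For \(M=(\Z\Gamma)^d/J\), regard \(J_F\) as a subgroup of \(\Z^{F\times[d]}\) and define
\[
        \eta(\lambda)=\inf_F\frac{\Delta_\lambda(J_F)}{|F|}.
\]
This is a nondecreasing function of \(\lambda\), and \(0\leq\eta(\lambda)\leq\lambda d\). The next lemma is a version of the familiar infimum rule for submodular functions \cite{MO}.

\begin{lemma}\label{lem:inf}
Let \((F_k)\) be a F\o lner sequence and let \(\Lambda_k\leq J_{F_k}\). Suppose that, for each \(r\in J\), we have \(sr\in\Lambda_k\) for all but \(o(|F_k|)\) elements \(s\in F_k\). Then \(\Delta_\lambda(\Lambda_k)/|F_k|\to\eta(\lambda)\) for every \(\lambda\geq0\).
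\end{lemma}

\begin{proof}
Since \(\Lambda_k\leq J_{F_k}\), every term of the sequence is at least \(\eta(\lambda)\). For the other direction, fix a nonempty finite set \(E\subseteq\Gamma\) and a lattice \(L\leq J_E\) with \(v_\lambda(L)=\Delta_\lambda(J_E)\). For \(A\subseteq F_k\), put
\[
        \Psi(A)=\Delta_\lambda\bigl(\Lambda_k\cap\Z^{A\times[d]}\bigr),
\]
with coranks computed in \(\Z^{A\times[d]}\). Then \(0\leq\Psi(A)\leq\lambda d|A|\). Applying \eqref{eq:submod} to minimizers for \(A\) and \(A'\) gives
\[
        \Psi(A\cup A')+\Psi(A\cap A')\leq\Psi(A)+\Psi(A').
\]

Order \(F_k\), and let \(b(u)\) be the increase in \(\Psi\) when \(u\) is added to the set of all its predecessors. Submodularity gives \(\Psi(A)\geq\sum_{u\in A}b(u)\), with equality for \(A=F_k\). Each \(u\in F_k\) lies in \(sE\) for exactly \(|E|\) values of \(s\). Hence
\[
        |E|\,\Delta_\lambda(\Lambda_k)=|E|\,\Psi(F_k)\leq\sum_{s\in F_kE^{-1}}\Psi(sE\cap F_k).
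\]
The sum has \((1+o(1))|F_k|\) terms, each at most \(\lambda d|E|\). As \(L\) is finitely generated, all but \(o(|F_k|)\) of the indices \(s\) satisfy \(sE\subseteq F_k\) and \(sL\leq\Lambda_k\). The corresponding terms are at most \(v_\lambda(L)\). Thus \(\limsup\Delta_\lambda(\Lambda_k)/|F_k|\leq\Delta_\lambda(J_E)/|E|\), and \(E\) was arbitrary.
\end{proof}

The hypothesis of the lemma holds for \(\Lambda_k=J_{F_k}\), by the F\o lner property.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(x_1,\ldots,x_d\) be the standard generators of \(M\), and let \(E_K\) be the set of their integer combinations with coefficients in \([-K,K]\). Then \(|\sum_{s\in F}sE_K|=N_K(J_F)\). Any finite \(E\subseteq M\) is contained in \(\sum_{u\in S}uE_K\) for some \(K\) and some finite \(S\subseteq\Gamma\). In that case
\[
        \Bigl|\sum_{s\in F}sE\Bigr|\leq N_{K|S|}(J_F)\,\bigl(2K|S|+1\bigr)^{d|FS\setminus F|}.
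\]
Theorem~\ref{thm:peters} therefore gives
\[
        h(M)=\sup_Kh_K,\qquad h_K=\lim_{k\to\infty}\frac{\log N_K(J_{F_k})}{|F_k|}.
\]
By Corollary~\ref{cor:box} and Lemma~\ref{lem:inf},
\[
        -d\left(\frac{4C_0^2e^{2\lambda}}{K}+2e^{-K}\right)\leq h_K-\eta(\lambda)\leq d\pi\bigl(K+\tfrac12\bigr)^2e^{-2\lambda}.
\]
Let \(K\to\infty\) in the first inequality and \(\lambda\to\infty\) in the second. We obtain
\begin{equation}\label{eq:eta}
        h(M)=\sup_{\lambda\geq0}\eta(\lambda).
\end{equation}

Let \(g(\varepsilon)\) be the infimum in the statement of the theorem. Then \(\eta(\lambda)\leq g(\varepsilon)+\lambda\varepsilon\) for all \(\varepsilon>0\), so \(\eta(\lambda)\leq\lim_{\varepsilon\downarrow0}g(\varepsilon)\). On the other hand, any \(L\leq J_F\) either has corank greater than \(\varepsilon|F|\) or satisfies \(\log\det L\geq g(\varepsilon)|F|\). Hence \(\eta(\lambda)\geq\min\{\lambda\varepsilon,g(\varepsilon)\}\), and \(\sup_\lambda\eta(\lambda)\geq g(\varepsilon)\) for all \(\varepsilon>0\). Together with \eqref{eq:eta}, this proves the theorem.
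\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fp}]
Each \(r\in J\) is a finite integer combination of translates of the \(f_j\). So the lattices \(\Lambda_k=R_{F_k}\) satisfy the hypothesis of Lemma~\ref{lem:inf}. Suppose that \(e^\lambda\geq\max\{1,|f_1|,\ldots,|f_t|\}\). By Lemma~\ref{lem:min}(a), some minimizer of \(v_\lambda\) in \(R_F\) has the same rank as \(R_F\), and therefore equals \(R_F\). Consequently
\[
        \frac{\log\det R_{F_k}+\lambda\corank R_{F_k}}{|F_k|}\longrightarrow\eta(\lambda)
\]
for all such \(\lambda\). Using two values of \(\lambda\), we see that \(\delta\) and \(\tau\) exist. Then \(\eta(\lambda)=\tau+\lambda\delta\) for all large \(\lambda\), and \eqref{eq:eta} completes the proof.
\end{proof}

\section{Vanishing sums of roots of unity}
Let \(\Omega_n\leq\Z^{\mu_n}\) be the lattice of all \((a_\zeta)\) with \(\sum a_\zeta\zeta=0\), and put
\[
        \theta_n(\lambda)=\frac{\Delta_\lambda(\Omega_n)}{n}.
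\]
If \(n\mid n'\), then \(\Omega_{n'}\) contains the direct sum of \(n'/n\) copies of \(\Omega_n\), one on each coset of \(\mu_n\). If moreover \(n\) and \(n'\) have the same prime factors, then \([\Q(\mu_{n'}):\Q(\mu_n)]=n'/n\). Coset representatives are then linearly independent over \(\Q(\mu_n)\), so \(\Omega_{n'}\) equals this direct sum. Lemma~\ref{lem:min}(b) gives
\begin{equation}\label{eq:mono}
        \theta_{n'}(\lambda)\leq\theta_n(\lambda)\quad\text{if }n\mid n',
        \quad\text{with equality if \(n\) and \(n'\) have the same prime factors.}
\end{equation}
It therefore suffices to study squarefree \(n\). For \(m\mid n\), put
\[
        \nu(m)=\frac{\varphi(n/m)}{n}=\prod_{p\mid m}\frac1p\prod_{p\mid n/m}\left(1-\frac1p\right).
\]
This is the law of the product of a random set of prime factors of \(n\), in which each \(p\) is included independently with probability \(1/p\). Form a graph on the divisors of \(n\) by joining \(m\) to \(mp\) with an edge of weight \(\nu(mp)\log p\). For a set \(S\) of divisors, let \(\cut(S)\) be the total weight of the edges with exactly one endpoint in \(S\).

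\begin{lemma}\label{lem:cut}
If \(n\) is squarefree, then
\[
        \theta_n(\lambda)=\min_{S\ni1}\bigl(\tfrac12\cut(S)+\lambda\nu(S)\bigr).
\]
\end{lemma}

\begin{proof}
Identify \(\Z^{\mu_n}\) with \(\Z[x]/(x^n-1)\), so that \(\Omega_n\) is the ideal generated by \(\Phi_n\). This ideal is primitive. By Lemma~\ref{lem:min}(c), some minimizer \(L\) is a primitive ideal contained in it. The primitive ideals are the ideals generated by monic divisors of \(x^n-1\). So it is enough to minimize over the ideals \(L=(f)\), where
\[
        f=\prod_{m\in S}\Phi_{n/m}\qquad\text{and}\qquad1\in S.
\]
The corank of \(L\) is \(\deg f=n\nu(S)\).

Put \(g=(x^n-1)/f\) and \(L'=(g)\). By Parseval's identity on \(\mu_n\), the lattice \(L'\) consists of the integer vectors orthogonal to \(L\). A primitive sublattice of \(\Z^n\) and its integer orthogonal complement have the same determinant. Hence
\[
        (\det L)^2=[\Z^n:L\oplus L']=\bigl|\Z[x]/(f,g)\bigr|=|\Res(f,g)|.
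\]
For \(a>b\), the resultant \(|\Res(\Phi_a,\Phi_b)|\) equals \(p^{\varphi(b)}\) if \(a/b\) is a power of the prime \(p\), and equals \(1\) otherwise \cite{Ap}. Since \(n\) is squarefree, the only pairs that contribute are \(a=n/m\), \(b=n/(mp)\), with exactly one of \(m\) and \(mp\) in \(S\). Thus \(2\log\det L=n\cut(S)\).
\end{proof}

The choice \(S=\{1\}\) gives
\begin{equation}\label{eq:root}
        \theta_n(\lambda)\leq\frac{\varphi(n)}{n}\biggl(\frac12\sum_{p\mid n}\frac{\log p}{p-1}+\lambda\biggr).
\end{equation}
We shall use Mertens' estimates in the form
\begin{equation}\label{eq:mertens}
        \prod_{q<x}\left(1-\frac1q\right)\sim\frac{e^{-\gamma}}{\log x},
        \qquad
        \biggl|\sum_{q<x}\frac{\log q}{q-1}-\log x\biggr|\leq c_1\quad(x\geq2),
\end{equation}
where \(c_1\) is an absolute constant.

Both of our lower bounds compare a cut with a flow, as in the method of canonical paths \cite{JS}. Flows on the divisibility graph with the weights \(\log p\) have also been used recently in the study of primitive sets \cite{ABL}.

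\begin{lemma}\label{lem:path}
Let \(P\) be a set of primes and put \(C_P=\prod_{p\notin P}(1-1/p)^{-1}\in[1,\infty]\). Then
\[
        \sup_{\lambda\geq0}\ \inf_n\theta_n(\lambda)=\tfrac12e^{-\gamma}C_P,
\]
where \(n\) ranges over the squarefree integers with all prime factors in \(P\).
\end{lemma}

\begin{proof}
Put \(\kappa(x)=\prod_{q\in P,\,q<x}(1-1/q)\). By \eqref{eq:mertens}, \(\kappa(x)\log x\to e^{-\gamma}C_P\) as \(x\to\infty\). Suppose that \(C_P<\infty\), and let \(n\) be the product of the primes of \(P\) below \(x\). By \eqref{eq:root} and \eqref{eq:mertens},
\[
        \theta_n(\lambda)\leq\kappa(x)\bigl(\tfrac12\log x+\tfrac12c_1+\lambda\bigr).
\]
The right side tends to \(\frac12e^{-\gamma}C_P\), which proves the upper bound.

For the lower bound, fix an integer \(z\geq2\) and put \(A_z=\inf_{p>z}\kappa(p)\log p>0\). Let \(n\) be as in the statement and let \(S\ni1\). Choose a random set of prime factors of \(n\) as in the description of \(\nu\). Starting from \(1\), multiply in the chosen primes that exceed \(z\), in decreasing order. This produces a random path in the graph.

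The path can pass from \(m\) to \(mp\) only if \(p>z\) and \(p\) is smaller than every prime factor of \(m\). It does so exactly when the chosen primes \(\geq p\) are the prime factors of \(mp\). This has probability
\[
        \nu(mp)\prod_{q\mid n,\ q<p}\left(1-\frac1q\right)^{-1}
        \leq\frac{\nu(mp)}{\kappa(p)}\leq\frac{\nu(mp)\log p}{A_z}.
\]
Similarly, the path ends at a given \(m\) with probability at most \(\nu(m)\prod_{q\leq z}(1-1/q)^{-1}\leq z\nu(m)\). The path starts in \(S\), so it either ends in \(S\) or uses an edge leaving \(S\). Therefore
\[
        1\leq z\nu(S)+\frac{\cut(S)}{A_z}.
\]
Lemma~\ref{lem:cut} now gives \(\theta_n(\lambda)\geq A_z/2\) whenever \(\lambda\geq zA_z/2\), uniformly in \(n\). Finally, \(A_z\to e^{-\gamma}C_P\) as \(z\to\infty\).
\end{proof}

When no small prime is missing from \(n\), the minimum can be found exactly.

\begin{lemma}\label{lem:flow}
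If \(n\) is a primorial and \(\lambda\geq c_1/2\), then equality holds in \eqref{eq:root}.
\end{lemma}

\begin{proof}
For a divisor \(m>1\) of \(n\), let \(p(m)\) be its least prime factor. Send the amount \(\nu(m)\log p(m)\) along the edge from \(m/p(m)\) to \(m\). This amount is the full weight of the edge. The total flow out of \(1\) is then \(\cut(\{1\})\). A vertex \(m>1\) receives \(\nu(m)\log p(m)\). Every prime \(q<p(m)\) divides \(n\), so by \eqref{eq:mertens} this vertex sends out
\[
        \sum_{q<p(m)}\nu(mq)\log q=\nu(m)\sum_{q<p(m)}\frac{\log q}{q-1}\geq\nu(m)\log p(m)-c_1\nu(m).
\]
The net flow out of a set \(S\ni1\) is thus at least \(\cut(\{1\})-c_1\nu(S\setminus\{1\})\). It is also at most \(\cut(S)\). Hence \(S=\{1\}\) is a minimizer in Lemma~\ref{lem:cut}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We have \(S_R(n)=B_R(\Omega_n)\). By Lemma~\ref{lem:flow} and \eqref{eq:mertens}, for each fixed \(\lambda\geq c_1/2\) the numbers \(\theta_n(\lambda)\) tend to \(e^{-\gamma}/2\) along the primorials. Every squarefree integer divides all large primorials. So \eqref{eq:mono} shows that \(\theta_n(c_1/2)\geq e^{-\gamma}/2\) for every \(n\). Lemma~\ref{lem:lower} gives the lower bound, with \(R_0=2C_0e^{c_1/2}\).

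Along the primorials, Lemma~\ref{lem:upper} gives
\[
        \limsup\frac{\log S_R(n)}{n}\leq\frac{e^{-\gamma}}2+\pi\bigl(R+\tfrac12\bigr)^2e^{-2\lambda}
\]
for every \(\lambda\geq c_1/2\). Now let \(\lambda\to\infty\).
\end{proof}

\section{Reduction from multiplicative groups to roots of unity}
It remains to prove Theorem~\ref{thm:abelian}. Let \(G\) be as in that theorem. For a subgroup \(H\leq G\), write the ring generated by \(H\) as \(\Z H/J\), and let \(\eta_H\) be the corresponding function \(\eta\). The lattice \(J_F\) depends only on the finite set \(F\), and not on the subgroup containing it. Consequently \(\eta_H\), and hence \(h(H)\), can only decrease when \(H\) is enlarged. Also,
\begin{equation}\label{eq:fg}
        \eta_G(\lambda)=\inf_H\eta_H(\lambda),
\end{equation}
where \(H\) ranges over the finitely generated subgroups of \(G\). The two cases of the theorem differ in whether this infimum commutes with the supremum in \eqref{eq:eta}.

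\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
(i) Let \(f\neq0\) be a relation supported on a finitely generated torsion-free subgroup \(H_0\), and put \(\lambda_0=\log|f|\). Let \(H\) be any subgroup with \(H_0\leq H\leq G\). The ring \(\Z H_0\) is a domain and \(\Z H\) is a free module over it, so the translates of \(f\) by elements of \(H\) are linearly independent.

Take a F\o lner sequence \((F_k)\) in \(H\). By Lemma~\ref{lem:min}(a), there are minimizers \(L_k\leq J_{F_k}\) of \(v_{\lambda_0}\) whose spans contain all translates of \(f\) supported on \(F_k\). These have corank \(o(|F_k|)\). Theorem~\ref{thm:main} and Lemma~\ref{lem:inf} give
\[
        h(H)\leq\liminf_{k\to\infty}\frac{\log\det L_k}{|F_k|}\leq\eta_H(\lambda_0).
\]
By \eqref{eq:eta}, \(h(H)=\eta_H(\lambda_0)\leq\lambda_0\). This applies to \(G\) and to every finitely generated subgroup containing \(H_0\). By monotonicity, only these subgroups matter in \eqref{eq:fg} and in \(\inf_Hh(H)\). The assertion follows.

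(ii) The field has characteristic zero, since otherwise the trivial subgroup would satisfy a relation. A finitely generated subgroup of \(G\) has the form \(H=\mu_n\times H_0\) with \(H_0\) free abelian. By hypothesis, a basis of \(H_0\) is algebraically independent over \(\Q\), and hence over \(\Q(\mu_n)\). So the elements of \(H_0\) are linearly independent over \(\Q(\mu_n)\).

It follows that, for a finite set \(B\subseteq H_0\), the lattice \(J_{\mu_nB}\) is the direct sum of \(|B|\) copies of \(\Omega_n\). Let \(B\) run through a F\o lner sequence of \(H_0\). Lemmas~\ref{lem:min}(b) and~\ref{lem:inf} give \(\eta_H(\lambda)=\theta_n(\lambda)\). By \eqref{eq:fg} and \eqref{eq:mono},
\[
        \eta_G(\lambda)=\inf_n\theta_n(\lambda),
\]
where \(n\) ranges over the squarefree integers with all prime factors in \(P\). The formula for \(h(G)\) now follows from \eqref{eq:eta} and Lemma~\ref{lem:path}.
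\end{proof}

\end{document}
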